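\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Or}{\mathcal O}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{Exponential moments, multiplicative chaos and the maximum of dimer height functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study exponential moments of the height function of periodic planar dimer models in the liquid phase, with any number of real charges of any size. We show that they equal their Gaussian prediction up to a bounded factor, uniformly in the positions of the charges. For distant charges, they split into one-point constants and a Coulomb interaction. For lozenge tilings, the constants are given by Barnes' $G$-function. We deduce that the exponential of the height function converges to Gaussian multiplicative chaos in the whole subcritical phase, and that its maximum at scale $L$ is asymptotic to $\frac{\sqrt2}{\pi}\log L$. These two results also hold in the interior of domino tilings of Temperleyan domains.
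\end{abstract}

\section{Introduction}

\paragraph{Dimer height functions.}
Let $\mathcal L$ be a connected, simple, locally finite bipartite graph, embedded in $\R^2=\C$ with piecewise smooth edges and bounded faces. We assume that $\mathcal L$ and its positive edge weights are invariant under a lattice $\Gamma$ of covolume $1$, with equally many white and black vertices per period. A dimer configuration is a perfect matching of $\mathcal L$. We orient each edge $e$ from its white end $w_e$ to its black end $b_e$, and write $K(e)=K(w_e,b_e)$ for a real periodic Kasteleyn matrix. Its Fourier transform is the finite matrix
\[
\widehat K(k)_{w,b}=\sum_{b'\in b+\Gamma}K(w,b')e^{ik\cdot(b'-w)},\qquad k\in\R^2 .
\]
Let $\Gamma^*=\{k:k\cdot\Gamma\subset2\pi\mathbb Z\}$. We assume one of the following, where zeros are counted modulo $\Gamma^*$.
\begin{itemize}
\item[(i)] $\det\widehat K$ has exactly two zeros $k_0\neq-k_0$, and its differential $\R^2\to\C$ is invertible there.
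\item[(ii)] $\det\widehat K$ has exactly one zero $k_0=-k_0$, the kernel of $\widehat K(k_0)$ has dimension two, and the quadratic Taylor term of $\det\widehat K$ at $k_0$ vanishes only at the origin.
\end{itemize}
Once the magnetic field is absorbed in the weights, (i) covers all liquid ergodic Gibbs measures of Kenyon, Okounkov and Sheffield \cite{KOS}, except for finitely many which correspond to real nodes of the spectral curve. Condition (ii) is its counterpart at a node. All liquid measures for lozenge tilings and for domino tilings satisfy (i). After an area-preserving linear map, we may and do assume that the lowest Taylor term of $\det\widehat K$ at $k_0$ has a rotation invariant modulus.

The Gibbs measure $\Prob$ is determinantal \cite{KOS}: distinct edges $e_1,\dots,e_n$ are all present with probability
\begin{equation}\label{det}
\prod_{j=1}^nK(e_j)\,\det\big[G(b_{e_i},w_{e_j})\big]_{i,j=1}^n,\qquad
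G(b,w)=\int_{\R^2/\Gamma^*}\widehat K(k)^{-1}_{b,w}\,e^{ik\cdot(b-w)}\frac{dk}{(2\pi)^2}.
\end{equation}
The centered height function $h$ is constant on faces, and it increases by $1_e-\Prob(e)$ when $e$ is crossed from right to left. Here $1_e$ indicates that $e$ is present. We view $h$ as a function on the plane, defined up to an additive constant. It satisfies the deterministic bound
\begin{equation}\label{lip}
|h(x)-h(y)|\le C(1+|x-y|).
\end{equation}

\paragraph{Exponential moments.}
The variance of $h(x)-h(y)$ grows like $\pi^{-2}\log|x-y|$ \cite{KOS}, and smooth averages of $h$ converge to the Gaussian free field, see e.g.\ \cite{Ken01,dT}. It is natural to expect that $e^{uh}$ converges to the corresponding multiplicative chaos (Liouville) measure, and that $h$ has the extreme values of a log-correlated field. Both questions concern rare high points, which smooth averages do not detect. They call for the asymptotics of
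\[
\E\exp\sum_{j}u_jh(x_j),\qquad u_j\in\R,\quad \sum_ju_j=0 .
\]

One case is classical. In the honeycomb lattice, parallel edges along a line form a discrete sine process of some density $\theta/\pi$ \cite{KenLect}. If $x$ and $y$ are separated by $n$ such edges, the moment is a Toeplitz determinant with two jumps, and \cite{Basor,DIK} give
\begin{equation}\label{toep}
\E e^{u(h(x)-h(y))}=\Big[\mathsf G\big(1+\tfrac{u}{2\pi i}\big)\mathsf G\big(1-\tfrac{u}{2\pi i}\big)\Big]^2(2n\sin\theta)^{\frac{u^2}{2\pi^2}}(1+o(1))
\end{equation}
as $n\to\infty$, where $\mathsf G$ is Barnes' function. For points in general position, the closest results concern imaginary charges in a bounded range. These electric correlators were studied by Pinson \cite{Pinson} on the square lattice and by Dub\'edat \cite{Dub} on a class of isoradial graphs. On the square lattice, cumulants of order at least three of height differences are known to be bounded, even for weakly interacting dimers \cite{GMT}.

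More is known in random matrix theory. Charlier and Claeys \cite{CC} showed that the $m$-point exponential moments of the Airy counting function are asymptotically a product of $1$-point moments and a covariance factor. Uniform estimates for Toeplitz determinants are in \cite{Fahs}, and the consequences for chaos and rigidity are developed in \cite{LOS,CFLW}; see \cite{CMNN} for circular $\beta$-ensembles. Two-dimensional chaos has been obtained from matrix Brownian motions \cite{BF,Keles} and from non-Hermitian matrices \cite{CL}. For dimers, we know of no earlier result on real charges of arbitrary size in general position, on convergence to chaos, or on the sharp constant for the maximum over a two-dimensional region.

\paragraph{Main results for exponential moments.}
Fix a smooth radial probability density $\rho$ supported in the unit disk. Let $\rho_s=s^{-2}\rho(\cdot/s)$, $\rho_0=\delta_0$ and $h_s=h*\rho_s$. A \emph{charge configuration} is a finite sum
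\[
\mu=\sum_ju_j\rho_{s_j}(\cdot-x_j),\qquad u_j\in\R,\quad s_j\ge0,\quad \sum_ju_j=0 .
\]
We say that it is supported in a disk if all the disks $B(x_j,s_j)$ are contained in it. We write
\[
X(\mu)=\int h\,d\mu,\qquad Z(\mu)=\E e^{X(\mu)},\qquad
\Q(\mu,\nu)=-\frac1{2\pi^2}\iint\log|x-y|\,d\mu(x)d\nu(y),
\]
and $\Q(\mu)=\Q(\mu,\mu)$. The first theorem allows the charges to merge in any way.

\begin{theorem}\label{thm1}
For every $M>0$ there is $C>0$ such that all charge configurations with $\sum_j|u_j|\le M$ satisfy
\begin{equation}\label{unif}
\Big|\log Z(\mu)+\frac1{4\pi^2}\sum_{j,k}u_ju_k\log\max\{|x_j-x_k|,s_j,s_k,1\}\Big|\le C .
\end{equation}
If moreover $s_j\ge t\ge1$ for all $j$, then
\begin{equation}\label{smooth}
\big|\log Z(\mu)-\tfrac12\Q(\mu)\big|\le Ct^{-1/3}.
\end{equation}
\end{theorem}

Next, suppose that $s_1=\dots=s_m=0$, that $x_1,\dots,x_m$ lie in faces $f_1,\dots,f_m$, and that $s_j>0$ for $j>m$. Let $\Q^\circ(\mu)$ be $\Q(\mu)$ without the $m$ infinite self-interactions. Let $r$ be the smallest of the distances $|x_j-x_k|$, $j<k\le m$, and of the radii $s_j$, $j>m$.

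\begin{theorem}\label{thm2}
There are constants $C_f(u)>0$, depending on $u\in\R$ and on the face $f$ modulo $\Gamma$, such that for fixed real charges
\begin{equation}\label{fact}
Z(\mu)=e^{\frac12\Q^\circ(\mu)}\prod_{j=1}^mC_{f_j}(u_j)\,(1+o(1)),\qquad r\to\infty,
\end{equation}
uniformly in the positions and radii. In particular, if $u_1+\dots+u_m=0$,
\[
\E\prod_{j=1}^me^{u_jh(x_j)}=\prod_{j=1}^mC_{f_j}(u_j)\prod_{j<k}|x_j-x_k|^{-\frac{u_ju_k}{2\pi^2}}\,(1+o(1)).
\]
For lozenge tilings of any liquid slope,
\begin{equation}\label{loz}
C_f(u)=\Big(\frac{2\sin(\pi\Prob(e))}{d_e}\Big)^{\frac{u^2}{4\pi^2}}\mathsf G\big(1+\tfrac{u}{2\pi i}\big)\mathsf G\big(1-\tfrac{u}{2\pi i}\big),
\end{equation}
where $e$ is any edge and $d_e$ is the distance between the centers of its two faces.
\end{theorem}

\begin{remark}
Theorem \ref{thm2} is a two-dimensional counterpart of the factorization in \cite{CC}, and the plan of the proof is taken from that paper. One differentiates the logarithm of a determinant in a deformation parameter, expresses the result through an inverse problem, solves this problem approximately with a Szeg\H o type function, and integrates from a known case. Here the inverse problem is a Kasteleyn equation. The idea of comparing it with a twisted Cauchy--Riemann equation comes from \cite{Dub}. On a general periodic graph, we have no explicit local parametrix near a charge. We avoid it by also differentiating in the \emph{radii} of the charges. At large radii the global parametrix suffices, and by \eqref{lip} bounded radii contribute a bounded factor, however large the charges are.
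\end{remark}

\paragraph{Main result for chaos and extreme values.}
We treat the plane and bounded domains together. Let $U\subset\C$ be open. For large $L$, let $\Prob^L$ be a dimer measure on a subgraph of $\mathcal L$, and let $h$ be its centered height function, with some choice of the additive constant. We assume the following.
\begin{itemize}
\item[(H1)] For each compact $S\subset U$ and large $L$, the subgraph agrees with $\mathcal L$ in $LS$, and \eqref{det} holds there with $G$ replaced by a kernel $G^L$ such that $|G^L-G|\le C_S/L$.
\item[(H2)] The variables $\sqrt2\pi h_{\eta L}(Lx)$, with $\eta>0$ and $\overline{B(x,\eta)}\subset U$, converge in finite-dimensional distributions to $\Psi_\eta(x)=\Psi*\rho_\eta(x)$. Here $\Psi$ is a centered Gaussian field with covariance $-\log|x-y|+g(x,y)$, and $g$ is smooth.
\end{itemize}
There are two basic examples. The first is $\Prob^L=\Prob$ and $U=\C$, with $h_L(0)=0$; then (H2) follows from \eqref{smooth}. The second is the uniform domino tiling of Temperleyan polyominoes approximating a smooth Jordan domain $U$, as in \cite{Ken01}. Then (H1) is Kenyon's theorem that the coupling function differs from that of $\mathbb Z^2$ by $\Or(1/L)$ away from the boundary \cite{Ken00}, and (H2) is the main theorem of \cite{Ken01}, with $\Psi$ the Dirichlet free field.

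Let $q(\epsilon)=2\pi^2\Q(\rho_\epsilon)=q(1)-\log\epsilon$. For $|\gamma|<2$, the multiplicative chaos
\begin{equation}\label{gmc}
\mathcal M_\gamma=\lim_{\epsilon\to0}e^{\gamma\Psi_\epsilon(x)-\frac{\gamma^2}2q(\epsilon)}dx
\end{equation}
exists as a limit in probability, and it almost surely charges every non-empty open set \cite{Ber,RV}. We write $f(x)$ for the face containing $x$.

\begin{theorem}\label{thm3}
Assume {\rm(H1)} and {\rm(H2)}. Let $|\gamma|<2$ and $u=\sqrt2\pi\gamma$. As $L\to\infty$,
\[
\frac{e^{uh(Lx)}}{C_{f(Lx)}(u)\,L^{\gamma^2/2}}\,dx\longrightarrow\mathcal M_\gamma
\]
in law for the vague topology on $U$, jointly with {\rm(H2)}. Moreover, for every compact $S\subset U$ with non-empty interior,
\[
\frac1{\log L}\max_{x\in S}h(Lx)\longrightarrow\frac{\sqrt2}\pi\qquad\text{in probability.}
\]
The same holds for $-h$.
\end{theorem}

\begin{remark}
Hypothesis (H1) requires a flat limit shape, so the hexagon and the Aztec diamond are not covered. We also do not treat $|\gamma|=2$ or lower order terms of the maximum.
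\end{remark}

\paragraph{Outline.}
Section \ref{s2} contains the differential identity. In Section \ref{s3} we construct a parametrix for the deformed Kasteleyn matrix and evaluate the identity asymptotically. We integrate it in Section \ref{s4}, which proves Theorems \ref{thm1} and \ref{thm2}. Theorem \ref{thm3} is proved in Section \ref{s5}. The facts that we need about $G$ are in the appendix. Constants may depend on $\mathcal L$, $\rho$ and $M$, but not on the number, positions or radii of the charges unless stated otherwise.

\section{Differential identity for $Z$}\label{s2}

\paragraph{Charges as edge weights.}
Given a smooth real vector field $A$, we set
\[
\omega_A(e)=\int_eA\cdot dx,\qquad K_A(e)=K(e)e^{\omega_A(e)},\qquad V=K_A-K .
\]
Suppose that $A$ has compact support and that $\mu$ has density $\curl A=\partial_1A_2-\partial_2A_1$. Stokes' theorem on each face gives
\begin{equation}\label{stokes}
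X(\mu)=\sum_e\omega_A(e)\big(1_e-\Prob(e)\big).
\end{equation}
Let $\Prob_\mu=Z(\mu)^{-1}e^{X(\mu)}\Prob$. For finitely supported $(c_e)$, expanding the product and using \eqref{det} shows that $\E\prod_e(1+c_e1_e)=\det(1+GT)$, where $T(w_e,b_e)=c_eK(e)$. Hence $\det(1+GV)>0$, and we can define
\[
G_A=(1+GV)^{-1}G .
\]
The quotient of two such determinants gives
\begin{equation}\label{tilt}
\E_\mu\prod_e(1+c_e1_e)=\det\big[\delta_{ee'}+c_eK_A(e)G_A(b_e,w_{e'})\big]_{e,e'} .
\end{equation}
In particular, $\Prob_\mu(e)=K_A(e)G_A(b_e,w_e)$ for every compactly supported $A$ with curl $\mu$.

Now let $\mu$ depend on a parameter, with derivative $\dot\mu=\curl A'$ for a compactly supported field $A'$. Then \eqref{stokes} yields the differential identity
\begin{equation}\label{diffid}
\frac{\dot Z}{Z}=\E_\mu X(\dot\mu)=\sum_e\omega_{A'}(e)\big(K_A(e)G_A(b_e,w_e)-\Prob(e)\big).
\end{equation}
We are free to use a different field $A$ in each term of this sum.

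\paragraph{Choice of gauge.}
Let $t\ge1$. A smooth function $\psi:\C\to\C$ is \emph{$(M,t)$-admissible} if
\begin{equation}\label{adm}
|\re\psi|\le M,\qquad|\nabla\psi|\le MW,\qquad|\nabla^2\psi|\le MW/t,
\end{equation}
for some finite convex combination $W(x)=\sum_jp_j(t+|x-y_j|)^{-1}$. Note that $W\le1/t$. With $\bar\partial=\frac12(\partial_1+i\partial_2)$, we associate to $\psi$ the real field $A$ given by
\begin{equation}\label{Apsi}
A_1+iA_2=-2\bar\partial\psi,\qquad\text{so that}\qquad\curl A=-\Delta\im\psi .
\end{equation}
Adding a real function $\chi$ to $\psi$ subtracts $\nabla\chi$ from $A$.

\begin{lemma}\label{gauge}
Let $\mu$ be supported in $B(0,D)$, with $\sum|u_j|\le M$ and all $s_j\ge t$. Let $\phi=-\frac1{2\pi}\log|\cdot|*\mu$. There is a $(CM,t)$-admissible $\psi$ with $\im\psi=\phi$, such that $\re\psi=0$ for $|x|\le2D$ and $A=0$ for $|x|\ge4D$. Given a point $w$, we can add a real function supported in $B(w,t)$ to $\psi$ so that $A(w)=0$, while keeping it $(CM,t)$-admissible.
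\end{lemma}

\begin{proof}
We have $|\nabla^k\phi|\le C\sum|u_j|(s_j+|x-x_j|)^{-k}$ for $k=1,2$. So $i\phi$ is admissible, with $y_j=x_j$ and $p_j$ proportional to $|u_j|$. The function
\[
\psi_\infty(x)=-\frac i{2\pi}\int\log(1-y/x)\,d\mu(y)
\]
is holomorphic for $|x|>D$. Its imaginary part is $\phi$, because $\mu$ has total mass zero. For $|x|\ge2D$ we have $|\nabla^k\psi_\infty|\le CM|x|^{-k}$, $k=0,1,2$, and $W\ge1/(2|x|)$. Take $\psi=i\phi+\vartheta(x/D)\re\psi_\infty$, where $\vartheta$ is smooth, vanishes for $|x|\le2$ and equals $1$ for $|x|\ge4$.

For the last claim, add $\zeta((x-w)/t)\,A(w)\cdot(x-w)$, where $\zeta$ is a bump function on the unit disk which equals $1$ near $0$. Then replace $W$ by its average with $(t+|x-w|)^{-1}$.
\end{proof}

\section{Asymptotic analysis of the deformed Kasteleyn matrix}\label{s3}

In the first two subsections, $\psi$ is any $(M,t)$-admissible function and $A$ is given by \eqref{Apsi}. The support of $A$ need not be compact. We write $\langle x\rangle=1+|x|$. All majorants below vary by a bounded factor over unit distances, so we pass freely between their sums over vertices and their integrals.

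\subsection{Global parametrix}

Lemma \ref{model} provides bounded Bloch functions $\alpha,\beta$ such that
\begin{equation}\label{Gas}
G(b,w)=2\re\frac{\alpha(b)\beta(w)}{\pi(b-w)}+\Or(|b-w|^{-2}).
\end{equation}
Thus $K$ behaves like $\bar\partial$ on slow modulations of $\alpha$, and we expect $K_A$ to behave like $e^{\psi}\bar\partial e^{-\psi}$. We define
\begin{equation}\label{param}
\widetilde G(b,w)=G(b,w)+2\re\big[\alpha(b)\beta(w)D(b,w)\big],\qquad D(x,y)=\frac{e^{\psi(x)-\psi(y)}-1}{\pi(x-y)} .
\end{equation}
The function $e^\psi$ plays the role of the Szeg\H o function. Since $\re\psi$ is bounded, $|\widetilde G(b,w)|\le C\langle b-w\rangle^{-1}$. The error of the parametrix is
\[
\mathcal E=(1+GV)\widetilde G-G .
\]

\begin{lemma}\label{err}
Suppose that $|A|\le a$, where $a(y)\le Ca(z)$ for $|y-z|\le1$. With $r_1=\langle b-z\rangle$ and $r_2=\langle z-w\rangle$, we have
\begin{equation}\label{errb}
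|\mathcal E(b,w)|\le C\int\Big(\frac{a(z)}{r_1^2r_2}+\frac{a(z)}{r_1r_2^2}+\frac{W(z)}{t\,r_1r_2}\Big)dz .
\end{equation}
\end{lemma}

\begin{proof}
Write $(GV\widetilde G)(b,w)=\sum_eG(b,w_e)V(e)\widetilde G(b_e,w)$, and note that $|V(e)|\le Ca(w_e)$. The edges within a bounded distance of $b$ or $w$ contribute at most the right hand side of \eqref{errb}. For the others, \eqref{adm}, \eqref{Gas} and \eqref{param} give, with $z=w_e$,
\begin{align*}
G(b,w_e)&=2\re\frac{\alpha(b)\beta(w_e)}{\pi(b-z)}+\Or(r_1^{-2}),\\
V(e)&=K(e)\,A(z)\cdot(b_e-w_e)+\Or(W(z)/t),\\
\widetilde G(b_e,w)&=2\re\frac{\alpha(b_e)\beta(w)e^{\psi(z)-\psi(w)}}{\pi(z-w)}+\Or\big(r_2^{-2}+W(z)r_2^{-1}\big).
\end{align*}
The error terms are accounted for in \eqref{errb}, since $|A|\le C/t$.

The product of the main terms splits into four sums, which form two conjugate pairs. We apply \eqref{quad1} and \eqref{quad2} to
\[
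F(z)=\frac{A(z)e^{\psi(z)-\psi(w)}}{\pi^2(b-z)(z-w)},
\]
and to its variant with the last exponential and $z-w$ conjugated, both smoothly cut off near $b$ and $w$. Their gradients are bounded by the integrand in \eqref{errb}. Removing the cutoffs from the resulting integral also costs at most \eqref{errb}, because $|b-w|$ is bounded below. The two sums containing $\beta\bar\alpha$ or $\bar\beta\alpha$ have no main term. By \eqref{Apsi}, the other two give
\[
-2\re\Big[\alpha(b)\beta(w)\int\frac1{\pi(b-z)}\,\frac{\bar\partial\psi(z)\,e^{\psi(z)-\psi(w)}}{\pi(z-w)}\,dz\Big].
\]
The second fraction is the distributional derivative $\bar\partial_zD(z,w)$, and $D(z,w)\to0$ as $z\to\infty$. By the Cauchy--Pompeiu formula, the integral equals $D(b,w)$. So the main term of $GV\widetilde G$ cancels $\widetilde G-G$.
\end{proof}

\subsection{Small norm problem}

\begin{proposition}\label{small}
There is $t_0=t_0(M)$ such that, for $t\ge t_0$, the operator $1+GV$ is invertible on $\ell^4$, and it and its inverse have norm at most $C$. If $A(w)=0$ at a white vertex $w$, then $G_A=(1+GV)^{-1}G$ satisfies
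\begin{equation}\label{col}
\|G_A(\cdot,w)-\widetilde G(\cdot,w)\|_4\le Ct^{-4/3}.
\end{equation}
\end{proposition}

\begin{proof}
Let $I_j$ denote convolution with $\langle x\rangle^{-j}$. We use
\begin{equation}\label{ineq}
\|I_1f\|_4\le C\|f\|_{4/3},\qquad\|I_2f\|_4\le C\|f\|_3,\qquad\|I_1(Wf)\|_4\le C\|f\|_4 .
\end{equation}
These are the Hardy--Littlewood--Sobolev, Young and Hardy inequalities. By convexity, it suffices to check the last one for the kernel $k(x,y)=|x-y|^{-1}|y|^{-1}$. It follows from Schur's test, since
\[
\int k(x,y)|y|^{-1/2}dy=C|x|^{-1/2},\qquad\int k(x,y)|x|^{-3/2}dx=C|y|^{-3/2}.
\]
As $|V(e)|\le CW(w_e)$, the operators $GV$ and $\widetilde GV$ are bounded on $\ell^4$.

By Lemma \ref{err} with $a=CW$, the kernel of $\mathcal EV$ is dominated by that of
\[
C\big(I_2WI_1W+I_1WI_2W+t^{-1}I_1WI_1W\big).
\]
H\"older's inequality gives $\|Wf\|_3\le\|W\|_{12}\|f\|_4\le Ct^{-5/6}\|f\|_4$, and therefore $\|\mathcal EV\|\le Ct^{-5/6}$. From the identity
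\[
(1+GV)(1-\widetilde GV)=1-\mathcal EV
\]
we see that $1+GV$ has a right inverse of norm at most $C$ for $t\ge t_0$. This applies uniformly to $\tau\psi$, $0\le\tau\le1$. The corresponding operators depend continuously on $\tau$ in norm and start at the identity. Whenever one of them is invertible, its inverse is the right inverse just found. Invertibility thus propagates from $\tau=0$ to $\tau=1$ in steps of fixed size.

If $A(w)=0$, we may take $a=C\min\{t^{-1},r_2t^{-2}\}$ in Lemma \ref{err}. Splitting at $r_2=t$, we find
\begin{equation}\label{norms}
\|a/r_2\|_3\le Ct^{-4/3},\qquad\|a/r_2^2\|_{4/3}\le Ct^{-3/2},\qquad\|W/r_2\|_{4/3}\le Ct^{-1/2}.
\end{equation}
For the last bound in the region $r_2>t$, we used H\"older's inequality and $\|W\|_{8/3}\le Ct^{-1/4}$. Now \eqref{ineq} gives $\|\mathcal E(\cdot,w)\|_4\le Ct^{-4/3}$. Since $G_A=\widetilde G-(1+GV)^{-1}\mathcal E$, this proves \eqref{col}.
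\end{proof}

\subsection{Asymptotics for the differential identity}

From now on, $t_0$ is large enough for Proposition \ref{small} to apply to the functions of Lemma \ref{gauge}. For a function $F$, let $F^*(z)=\sup_{|y-z|\le R_0}|F(y)|$, where $R_0$ is a large constant depending only on $\mathcal L$.

\begin{proposition}\label{mean}
Suppose that $\sum|u_j|\le M$ and that all $s_j\ge t\ge t_0$. Let $\nu=\curl A'$, where $A'$ is smooth and compactly supported, and let $\Lambda=\int(A')^*+t\int(\nabla A')^*$. Then
\[
|\E_\mu X(\nu)-\Q(\mu,\nu)|\le C\Lambda t^{-4/3}.
\]
\end{proposition}

\begin{proof}
Fix an edge $e$ with ends $w,b$, and use the gauge of Lemma \ref{gauge} with $A(w)=0$. Then $\omega_A(e)=\Or(t^{-2})$ and $\bar\partial\psi(w)=0$. The latter implies $\partial\psi(w)=2i\partial\phi(w)$, where $\partial=\frac12(\partial_1-i\partial_2)$. Hence $D(b,w)=\frac{2i}\pi\partial\phi(w)+\Or(t^{-2})$. By \eqref{param} and \eqref{col},
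\begin{equation}\label{edge}
\Prob_\mu(e)-\Prob(e)=\frac4\pi\re\big[i\,\partial\phi(w)\,K(e)\beta(w)\alpha(b)\big]+\Or(t^{-4/3}).
\end{equation}
We multiply by $\omega_{A'}(e)=A'(w)\cdot(b-w)+\Or((\nabla A')^*(w))$ and sum over $e$, using \eqref{quad1} with $F=i\partial\phi\,A'$. Since $|\nabla^k\phi|\le Ct^{-k}$ for $k=1,2$, we obtain, up to $\Or(\Lambda t^{-4/3})$,
\[
\frac2\pi\re\int i\,\partial\phi\,(A_1'+iA_2')=\frac1\pi\int\big(A_1'\partial_2\phi-A_2'\partial_1\phi\big)=\frac1\pi\int\phi\,d\nu=\Q(\mu,\nu).\qedhere
\]
\end{proof}

\section{Integration of the differential identity}\label{s4}

Let $\mu^{(t)}$ be obtained from $\mu$ by replacing each radius $s_j$ by $\max\{s_j,t\}$, and put
\[
\Delta(t)=\log Z(\mu^{(t)})-\tfrac12\Q(\mu^{(t)}).
\]

\subsection{Proof of Theorem \ref{thm1}}

We first vary the radii. With $x^\perp=(-x_2,x_1)$, we have $\partial_t\rho_t=\curl(-t^{-1}\rho_t(x)x^\perp)$. This field is supported in $B(0,t)$. It is $\Or(t^{-2})$, and its gradient is $\Or(t^{-3})$. Proposition \ref{mean} thus applies to $\nu=\partial_t\mu^{(t)}$ with $\Lambda\le C$. By \eqref{diffid}, except at the finitely many values $t=s_j$,
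\begin{equation}\label{flow}
|\Delta'(t)|\le Ct^{-4/3},\qquad t\ge t_0 .
\end{equation}

To find the constant of integration, we vary the size of the charges. If $t$ exceeds $t_0$ and all $|x_j|$ and $s_j$, then $\mu^{(t)}$ is supported in $B(0,2t)$. It is the curl of the field of Lemma \ref{gauge}, for which $\Lambda\le Ct$. Therefore
\begin{equation}\label{amp}
\log Z(\mu^{(t)})=\int_0^1\E_{\tau\mu^{(t)}}X(\mu^{(t)})\,d\tau=\tfrac12\Q(\mu^{(t)})+\Or(t^{-1/3}).
\end{equation}
So $\Delta(t)\to0$ as $t\to\infty$. Integrating \eqref{flow} from infinity gives
\begin{equation}\label{Delta}
|\Delta(t)|\le Ct^{-1/3},\qquad t\ge t_0 .
\end{equation}
This proves \eqref{smooth} for $t\ge t_0$. Next, \eqref{lip} gives $|X(\mu)-X(\mu^{(t_0)})|\le C$ deterministically. We also have
\[
\Q\big(\rho_s(\cdot-x),\rho_{s'}(\cdot-y)\big)=-\frac1{2\pi^2}\log\max\{|x-y|,s,s'\}+\Or(1).
\]
These two facts and \eqref{Delta} at $t=t_0$ prove \eqref{unif}, as well as \eqref{smooth} for $1\le t\le t_0$. \qed

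\subsection{Proof of Theorem \ref{thm2}}\label{s42}

Consider any sequence of configurations with $r\to\infty$. Passing to a subsequence, we assume that each $f_j$ has a fixed class modulo $\Gamma$. Moving $x_j$ inside $f_j$ leaves $Z(\mu)$ unchanged and changes $\Q^\circ(\mu)$ by $\Or(1/r)$. So we may take $x_j=y_j+v_j$ for $j\le m$, where $v_j\in\Gamma$ and $y_j$ is a marked point depending only on the class of $f_j$.

Fix $t\ge t_0$. For large $r$,
\begin{equation}\label{ratio}
\frac{Z(\mu)}{Z(\mu^{(t)})}=\E_{\mu^{(t)}}\prod_{j=1}^me^{u_jY_j},\qquad Y_j=h(x_j)-h_t(x_j).
\end{equation}
Each $Y_j$ is the translate by $v_j$ of a fixed finite linear combination of the variables $1_e-\Prob(e)$. By \eqref{tilt}, the right hand side is a centering factor times a determinant of fixed size, with $m\times m$ blocks.

Let $A$ be the field of $\mu^{(t)}$ from Lemma \ref{gauge}, with $D\ge r$. Translate by $-v_j$. The other charges produce a field $\Or(1/r)$ on bounded sets. Hence $A$ converges locally uniformly to the field $A_j$ of the admissible function
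\[
-\frac{iu_j}{2\pi}\log|\cdot|*\rho_t(\cdot-y_j).
\]
Let $V_j=K_{A_j}-K$. Then $GVf\to GV_jf$ in $\ell^4$ for finitely supported $f$. By Proposition \ref{small}, the operators $1+GV$ and their inverses are uniformly bounded, so both converge strongly. Consequently
\[
G_A(\cdot,w)\to G_{A_j}(\cdot,w)\quad\text{in }\ell^4
\]
for each fixed $w$. The $j$-th diagonal block therefore converges. The other blocks in its column tend to zero, since their rows move off to infinity. It follows that \eqref{ratio} tends to $\prod_jd_t(u_j,f_j)$, where $d_t(u,f)$ depends only on $t$, $u$ and the class of $f$. Each factor is positive, because it is the limit of $\E_{\mu^{(t)}}e^{u_jY_j}$ and $|Y_j|\le Ct$.

The potential of the other charges has gradient $\Or(1/r)$ on $B(x_j,t)$ if $t\le r/4$. Thus
\begin{equation}\label{self}
\Q(\mu^{(t)})=\Q^\circ(\mu)+\sum_{j=1}^mu_j^2\Q(\rho_t)+\Or(t/r).
\end{equation}
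Put $c_t(u,f)=\log d_t(u,f)+\frac12u^2\Q(\rho_t)$. From \eqref{Delta}, \eqref{ratio} and \eqref{self} we get
\begin{equation}\label{cauchy}
\limsup_{r\to\infty}\Big|\log Z(\mu)-\tfrac12\Q^\circ(\mu)-\sum_{j=1}^mc_t(u_j,f_j)\Big|\le Ct^{-1/3}.
\end{equation}
Apply this to $\mu=u(\delta_x-\rho_r(\cdot-x))$ with $x\in f$. The first two terms do not depend on $t$, so $c_t(u,f)$ is Cauchy as $t\to\infty$. We define $\log C_f(u)$ as its limit. Letting $t\to\infty$ in \eqref{cauchy} proves \eqref{fact}.

For the honeycomb lattice there is a single class of faces; write $C(u)=C_f(u)$. The point reflection in the center $x$ of a face preserves the weights and exchanges the colors. It preserves $\Prob$ by \eqref{det}, and it changes the sign of $h(x)-h_r(x)$. So \eqref{fact} with $m=1$ shows that $C(u)=C(-u)$. For two faces separated by $n$ edges parallel to $e$, \eqref{fact} then gives
\[
\E e^{u(h(x)-h(y))}=C(u)^2(nd_e)^{\frac{u^2}{2\pi^2}}(1+o(1)).
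\]
Comparison with \eqref{toep}, where $\theta=\pi\Prob(e)$, yields \eqref{loz}. \qed

\section{Bounded domains and multiplicative chaos}\label{s5}

In this section we assume (H1) and (H2). Expectations are taken under $\Prob^L$, and $Z^L(\mu)=\E e^{X(\mu)}$. Constants may also depend on the compact subset of $U$ under consideration.

\subsection{The differential identity in a small disk}

\begin{proposition}\label{dom}
For $x_0\in U$ and $M>0$ there is $\delta>0$ such that the following holds for configurations with $\sum|u_j|\le M$ supported in $B(Lx_0,2\delta L)$.
\begin{itemize}
\item[(a)] The estimate \eqref{unif} holds for $Z^L$ when $L$ is large.
\item[(b)] In the setting of Theorem \ref{thm2}, if $r\ge\epsilon L$ with $0<\epsilon\le\delta$ fixed, then
\[
\limsup_{L\to\infty}\Big|\log\frac{Z^L(\mu)}{Z^L(\mu^{(\epsilon L)})}-\sum_{j=1}^m\log C_{f_j}(u_j)-\tfrac12\Q^\circ(\mu)+\tfrac12\Q(\mu^{(\epsilon L)})\Big|\le C\epsilon^{1/4}.
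\]
\end{itemize}
\end{proposition}

\begin{proof}
Let $R=\delta L$ and $t_0\le t\le R$. We apply Lemma \ref{gauge} to $\mu^{(t)}$, with center $Lx_0$ and $D=3R$. All fields that occur are supported well inside $B=B(Lx_0,14R)$. Let $H=G^L-G$ on $B\times B$ and $H=0$ elsewhere. The identities of Section \ref{s2} hold with $G+H$ in place of $G$.

Since $|H|\le C/L$ and $\|W1_B\|_{4/3}\le CR^{1/2}$, the norm of $HV$ on $\ell^4$ is at most $CR/L=C\delta$. For small $\delta$, the operator $1+(G+H)V$ thus has a uniformly bounded inverse. The kernel $G_A^H=(1+(G+H)V)^{-1}(G+H)$ satisfies
\[
G_A^H(\cdot,w)-G_A(\cdot,w)=(1+(G+H)V)^{-1}\xi,\qquad\xi=H(1-VG_A)\delta_w .
\]
Work in the gauge $A(w)=0$. We have $\sum_{z\in B}W(z)\langle z-w\rangle^{-1}\le C(1+\log(R/t))\le C(R/t)^{1/4}$. Together with \eqref{col}, this gives
\[
\|\xi\|_\infty\le CL^{-1}\big((R/t)^{1/4}+R^{1/2}t^{-4/3}\big).
\]
The function $y=(1+(G+H)V)^{-1}\xi$ satisfies $\|y\|_4\le CR^{1/2}\|\xi\|_\infty$ and $y=\xi-(G+H)Vy$. Moreover, $|(G+H)(b,w')|\le C\langle b-w'\rangle^{-1}$. By the last bound in \eqref{norms},
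\[
\|y\|_\infty\le\|\xi\|_\infty+Ct^{-1/2}\|y\|_4\le C(R/t)^{1/2}\|\xi\|_\infty\le C\big(L^{-1/4}t^{-3/4}+t^{-4/3}\big).
\]
Also $|\Prob^L(e)-\Prob(e)|\le C/L$. Hence \eqref{edge}, Proposition \ref{mean} and \eqref{flow} hold for $\Prob^L$ with $t^{-4/3}$ replaced by $t^{-4/3}+L^{-1/4}t^{-3/4}$. Writing $\Delta^L$ for the analogue of $\Delta$, we obtain
\begin{equation}\label{flowL}
|\Delta^L(t)-\Delta^L(\epsilon L)|\le C(t^{-1/3}+\epsilon^{1/4}),\qquad t_0\le t\le\epsilon L\le R .
\end{equation}
The argument of \eqref{amp} gives $|\Delta^L(R)|\le C$. So $|\Delta^L(t_0)|\le C$, and (a) follows from \eqref{lip} as before.

For (b), note that $\|H\delta_w\|_4\le CR^{1/2}/L\to0$. The strong limits in Section \ref{s42} are therefore unchanged, and $Z^L(\mu)/Z^L(\mu^{(t)})\to\prod_jd_t(u_j,f_j)$ for fixed $t$. Combine this with \eqref{self} and \eqref{flowL}, and let $t\to\infty$.
\end{proof}

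\subsection{Proof of Theorem \ref{thm3}}

We follow the barrier method of Berestycki \cite{Ber}, which was adapted to asymptotically Gaussian fields in \cite{LOS,CFLW}. We take $0<\gamma<2$; all arguments apply equally to $-h$. Fix $x_0\in U$, and take $\delta$ from Proposition \ref{dom} with $M=100$. For $x\in B(x_0,\delta)$ and $0\le\eta\le\delta$, let
\[
\Phi_\eta(x)=\sqrt2\pi\big(h_{\eta L}(Lx)-h_{\delta L}(Lx_0)\big).
\]
If $\sum|\lambda_i|\le8$, Proposition \ref{dom}(a) gives, up to bounded factors,
\begin{equation}\label{mom}
\E\exp\sum_i\lambda_i\Phi_{\eta_i}(z_i)\asymp\prod_{i,j}\max\{|z_i-z_j|,\eta_i,\eta_j,L^{-1}\}^{-\lambda_i\lambda_j/2}.
\end{equation}
Define
\[
F_0(x)=\frac{e^{\gamma\Phi_0(x)}}{C_{f(Lx)}(u)L^{\gamma^2/2}},\qquad F_\epsilon(x)=e^{\gamma\Phi_\epsilon(x)-\frac{\gamma^2}2q(\epsilon)}\quad(\epsilon>0).
\]
Let $\varphi\ge0$ be continuous and supported in $B(x_0,\delta)$. The main step is to show that
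\begin{equation}\label{L1}
\lim_{\epsilon\to0}\limsup_{L\to\infty}\E\Big|\int\varphi\,(F_0-F_\epsilon)\,dx\Big|=0 .
\end{equation}
Below, $\eta,\eta'\in\{0,\epsilon\}$ and $L\ge1/\epsilon$.

\paragraph{The barrier.}
Choose $\gamma'\in(\gamma,2\gamma)$ so close to $\gamma$ that $\kappa=\gamma^2-\frac12(2\gamma-\gamma')^2<2$. For a large integer $n_0$, let $\mathcal A(x)$ be the event that $\Phi_{e^{-n}}(x)\le\gamma'n$ for all integers $n\in[n_0,\log L]$. Markov's inequality with exponent $\gamma'-\gamma$ and \eqref{mom} give, for these $n$,
\begin{equation}\label{bar}
\E\big[F_\eta(x);\,\Phi_{e^{-n}}(x)>\gamma'n\big]\le Ce^{-(\gamma'-\gamma)^2n/2}.
\end{equation}
The same bound holds with an extra factor $F_{\eta'}(y)$ if $|x-y|\ge\sigma>0$, with $C$ depending on $\sigma$. Summing \eqref{bar} over $n$ shows that inserting $1_{\mathcal A(x)}$ in \eqref{L1} causes an error which tends to zero as $n_0\to\infty$, uniformly in $\epsilon$ and $L$. It remains to show, for fixed $n_0$, that
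\[
J=\int\varphi\,(F_0-F_\epsilon)1_{\mathcal A(x)}\,dx
\]
satisfies $\lim_{\epsilon\to0}\limsup_{L\to\infty}\E J^2=0$. We write $\E J^2$ as an integral over pairs $(x,y)$.

\paragraph{Nearby points.}
Let $\epsilon\le\sigma\le e^{-n_0}$ and $|x-y|\le\sigma$. Take $n=\lfloor-\log\max\{|x-y|,\eta,L^{-1}\}\rfloor$ and $\lambda=2\gamma-\gamma'$. By \eqref{mom},
\[
\E\big[F_\eta(x)F_\eta(y);\mathcal A(x)\big]\le e^{\lambda\gamma'n}\,\E\big[F_\eta(x)F_\eta(y)e^{-\lambda\Phi_{e^{-n}}(x)}\big]\le Ce^{\kappa n}\le C|x-y|^{-\kappa}.
\]
The mixed terms in $J^2$ are non-positive. Such pairs thus contribute at most $C\sigma^{2-\kappa}$.

\paragraph{Distant points.}
For $|x-y|>\sigma$ the integrand is bounded, by \eqref{mom}. We show that it tends to zero pointwise. By the two-point version of \eqref{bar}, we may restrict both barriers to $n\le n_1$, with an error which vanishes as $n_1\to\infty$. The barriers then depend only on the vector
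\[
Y=\big(\Phi_{e^{-n}}(x),\Phi_{e^{-n}}(y)\big)_{n_0\le n\le n_1}.
\]
Let $\lambda$ be a vector with $\sum|\lambda_i|\le1$. We claim that
\begin{equation}\label{lap}
\lim_{L\to\infty}\E\big[F_\eta(x)F_{\eta'}(y)e^{\lambda\cdot Y}\big]=c_{\eta\eta'}\exp\big(\lambda\cdot m_{\eta\eta'}+\tfrac12\lambda\cdot\Sigma\lambda\big),
\end{equation}
where $\Sigma$ is the limiting covariance of $Y$, and $c_{\eta\eta'}$ and $m_{\eta\eta'}$ are continuous in $\eta,\eta'\ge0$.

For $\eta,\eta'>0$, this follows from (H2) and the uniform integrability given by \eqref{mom}. The Gaussian expression extends continuously to zero radii, because $x\ne y$. If a radius is zero, we replace it by a small $\epsilon'>0$. We have
\[
\tfrac12u^2\Q(\rho_{\epsilon'L})=\tfrac12\gamma^2\big(q(\epsilon')-\log L\big).
\]
So Proposition \ref{dom}(b) and \eqref{self} show that this replacement changes the expectation by a factor which tends to $1$ as $L\to\infty$ and then $\epsilon'\to0$. This proves \eqref{lap}.

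By \eqref{lap}, the law of $Y$ weighted by $F_\eta(x)F_{\eta'}(y)$ converges weakly to $c_{\eta\eta'}$ times a Gaussian law with mean $m_{\eta\eta'}$ and covariance $\Sigma$. Each coordinate has variance $n+\Or(1)>0$, so the boundary of the barrier event carries no mass. The four terms of the integrand thus have the same limit as $L\to\infty$ and then $\epsilon\to0$, and they cancel. Dominated convergence, followed by $\sigma\to0$, proves \eqref{L1}.

\paragraph{Convergence of the measures.}
Fix $\epsilon>0$. By (H2) and \eqref{mom}, the quantity $\E|F_\epsilon(x)-F_\epsilon(x')|$ is bounded and converges to its Gaussian value, which is small when $x'$ is close to $x$. So $\int\varphi F_\epsilon\,dx$ is approximated in mean by Riemann sums, with an error that vanishes as $L\to\infty$ and then the mesh tends to zero. It therefore converges in law to its Gaussian counterpart, jointly with (H2).

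We now multiply by $e^{uh_{\delta L}(Lx_0)}$, which is tight and converges jointly with the other variables. By \eqref{L1} and \eqref{gmc}, we obtain the stated convergence when tested against $\varphi$. The argument applies simultaneously to finitely many disks, so a partition of unity handles any finite family of test functions with compact support in $U$.

\paragraph{The maximum.}
Since $h_{\delta L}(Lx_0)$ is tight, it suffices to prove that $\max\Phi_0/\log L\to2$ on every small disk. By \eqref{mom} with $\lambda=2$,
\[
\Prob^L\big(\Phi_0(x)>2\log L+T\big)\le CL^{-2}e^{-2T}.
\]
A union bound over $\Or(L^2)$ faces gives the upper bound. For the lower bound, let $0<\gamma''<\gamma<2$ and $\varphi\not\equiv0$. Markov's inequality with exponent $\gamma''-\gamma$ and \eqref{mom} give
\[
\E\int\varphi F_0\,1\{\Phi_0(x)\le\gamma''\log L\}\,dx\le CL^{-(\gamma-\gamma'')^2/2}\to0 .
\]
On the other hand, $\int\varphi F_0\,dx$ converges in law to an almost surely positive variable. Hence $\Phi_0$ exceeds $\gamma''\log L$ somewhere on the support of $\varphi$, with probability tending to $1$. We conclude by letting $\gamma''\to2$. \qed

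\appendix
\section{The undeformed Kasteleyn matrix}

The expansion \eqref{Gas} goes back to \cite{KOS}. We include a proof to fix the normalization. Below, $b_e-w_e$ is viewed as a real vector, and the dot product is bilinear.

\begin{lemma}\label{model}
There are bounded functions $\alpha$ on black vertices and $\beta$ on white vertices such that \eqref{Gas} holds and
\begin{align}
\sum_eK(e)\beta(w_e)\alpha(b_e)\,F(w_e)\cdot(b_e-w_e)&=\frac12\int(F_1+iF_2)+\Or\Big(\int(\nabla F)^*\Big),\label{quad1}\\
\sum_eK(e)\beta(w_e)\overline{\alpha(b_e)}\,F(w_e)\cdot(b_e-w_e)&=\Or\Big(\int(\nabla F)^*\Big)\label{quad2}
\end{align}
for every $C^1$ function $F:\C\to\C^2$ with $F^*$ integrable.
\end{lemma}

\begin{proof}
Null vectors of $\widehat K(k_0)$ correspond to solutions of $K\alpha=0$ and $\beta K=0$ with
\[
\alpha(b+v)=e^{ik_0\cdot v}\alpha(b),\qquad\beta(w+v)=e^{-ik_0\cdot v}\beta(w),\qquad v\in\Gamma .
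\]
For such a pair, define
\[
N(p)=\sum_{e\bmod\Gamma}K(e)\beta(w_e)\alpha(b_e)\,p\cdot(b_e-w_e).
\]
The compression of $\widehat K(k_0+p)$ to these null vectors is $iN(p)+\Or(|p|^2)$.

In case (i), both null spaces are lines, and $N$ is proportional to the differential of $\det\widehat K$. In case (ii), they have real bases. The compression is then governed by a real $2\times2$ pencil $p_1N_1+p_2N_2$, whose determinant is proportional to the quadratic term of $\det\widehat K$. So $N_1^{-1}N_2$ has two non-real conjugate eigenvalues. We let $\alpha,\bar\alpha$ be its eigenvectors, and $\beta,\bar\beta$ the basis dual to $N_1\alpha,N_1\bar\alpha$. In these bases the pencil is $\operatorname{diag}(N(p),\overline{N(p)})$.

In both cases, our choice of coordinates makes $|N(p)|$ proportional to $|p|$. After conjugating $\alpha,\beta$ and changing the sign of $k_0$ if necessary, and rescaling $\beta$, we have $N(p)=\frac12(p_1+ip_2)$.

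By the Schur complement formula, the singular part of the integrand in \eqref{det} consists of the term
\[
\frac{\alpha(b)\beta(w)e^{ip\cdot(b-w)}}{iN(p)},\qquad p=k-k_0,
\]
and its conjugate counterpart near $-k_0$. Near each zero, the remaining amplitude has derivatives of order $j$ bounded by $C_j|p|^{-j}$, where $p$ is the displacement from that zero. A dyadic decomposition shows that it contributes $\Or(|b-w|^{-2})$. Since $iN(p)$ is the symbol of $\bar\partial$, whose fundamental solution is $1/(\pi z)$, we obtain \eqref{Gas}.

The coefficients in \eqref{quad1} are periodic. Comparing the sum over each class of edges with $\int F$, cell by cell, proves \eqref{quad1}. In case (ii), the same argument proves \eqref{quad2}, because the pencil is diagonal. In case (i), choose $v\in\Gamma$ with $e^{-2ik_0\cdot v}\ne1$. Translation by $v$ multiplies the coefficients in \eqref{quad2} by this number, and a summation by parts in the direction $v$ gives the result.
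\end{proof}

\end{document}
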